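\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\imun}{\sqrt{-1}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\pair}[2]{\langle #1, #2\rangle}

\title{A Kobayashi-Hitchin correspondence for K\"ahler fibrations:\\ weak solutions and analyticity of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We prove that a stable relatively K\"ahler class on a family of compact K\"ahler manifolds contains a weak solution of the fibered Einstein, or Wess-Zumino-Witten, equation, with vanishing Lelong numbers on almost every fiber. Stability is tested on slopes of subvarieties. The base has arbitrary dimension, and the class may be transcendental. The main ingredient is an extension of Siu's analyticity theorem to functions which are plurisubharmonic along the fibers, but only subharmonic in the horizontal directions. It also gives a numerical formula for the best lower bound on the horizontal mean curvature. An example shows that the weak solutions may all be unbounded.

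\tableofcontents

\section{Introduction}

Let $\pi:X\to B$ be a holomorphic submersion with connected fibers $X_b$ between compact connected K\"ahler manifolds of dimensions $n+m$ and $m$, where $n,m\ge1$. Choose a K\"ahler form $\omega_B$ with $\int_B\omega_B^m=1$, and put
\[
\beta:=\pi^*\omega_B,\qquad \Omega:=\beta^{m-1},\qquad dd^c:=\imun\partial\dbar .
\]
A closed real $(1,1)$-form $\omega$ on $X$, or its class $\alpha$, is \emph{relatively K\"ahler} if $\omega$ is positive along the fibers. The $\omega$-orthogonal complement of the fibers then gives a splitting $\omega=\omega_V+\omega_H$, and the function $\Lambda\omega_H:=\omega_H\wedge\Omega/\beta^m$ is the \emph{horizontal mean curvature}. This paper is about the \emph{fibered Einstein equation}
\begin{equation}\label{FE}
\Lambda\omega_H=c,\qquad\text{or equivalently}\qquad(\omega-c\beta)^{n+1}\wedge\Omega=0 .
\end{equation}
For $m=1$, it is a homogeneous Monge-Amp\`ere equation. For forms on $\mathbb P(E^*)$ induced by metrics on a vector bundle $E$, it is the Hermite-Einstein equation, see Kobayashi \cite{Kob}. By Donaldson \cite{Don} and Uhlenbeck-Yau \cite{UY}, the latter has a solution when $E$ is stable. We look for the counterpart of this theorem on an arbitrary fibration.

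Call an irreducible subvariety $Y\subset X$ \emph{horizontal} if $\pi(Y)=B$. If $\dim Y=m+d$, its \emph{slope} is
\[
\mu(Y):=\frac{\int_Y\alpha^{d+1}\cdot\Omega}{(d+1)\int_Y\alpha^d\cdot\beta^m}.
\]
The class $\alpha$ is \emph{semistable} (resp. \emph{stable}) if $\mu(Y)\ge\mu(X)$ (resp. $\mu(Y)>\mu(X)$) for all horizontal $Y\ne X$. For $\alpha=c_1(L)$ and generically smooth families $Y$, these notions are due to Feng-Liu-Wan \cite{FLW}. They showed that a solution of (\ref{FE}) forces semistability, and asked whether stability, or more generally polystability, gives a solution.

Finski \cite{Fin1} allowed arbitrary $Y$, and bounded the fibered Yang-Mills functionals from below by the Harder-Narasimhan slopes of $\pi_*L^k$. In \cite{Fin2}, he proved that the $L^1$-bound is sharp, and so characterized the line bundles for which (\ref{FE}) can be solved approximately in $L^1$. Zhang \cite{Zh2} recently bounded the associated energy from below for almost every complex realization of a projective model. These results concern line bundles, and they do not say whether approximate solutions converge. For vector bundles, convergence is precisely the point at which stability is used.

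The mean of $\Lambda\omega_H$ with respect to $\omega^n\wedge\beta^m$ is $\mu(X)$. Hence, for a smooth relatively K\"ahler form, (\ref{FE}) is equivalent to the \emph{linear} condition that
\begin{equation}\label{sub}
(\omega-\mu(X)\beta)\wedge\Omega\quad\text{is weakly positive},
\end{equation}
see (\ref{split}). This condition makes sense for currents. A current $\theta+dd^c\varphi$ satisfying it, with $\theta\in\alpha$ smooth, has a potential $\varphi$ which is $\theta$-plurisubharmonic on almost every fiber. Let $\varphi_t(x)$ be the supremum of $\varphi$ on the closed ball of radius $e^{-t}$ around $x$ \emph{in the fiber} through $x$, and let
\[
\nu(x):=-\lim_{t\to\infty}\varphi_t(x)/t
\]
be the fiberwise Lelong number. A \emph{weak solution} is a current in $\alpha$ which satisfies (\ref{sub}) and has $\nu\equiv0$ on almost every fiber.

Relatively K\"ahler forms $\omega_j\in\alpha$ are a \emph{sequence of approximate solutions} if $\inf_X\Lambda\omega_{j,H}\to\mu(X)$. By the above formula for the mean, the measures $(\omega_j-\mu(X)\beta)^{n+1}\wedge\Omega$ then tend to zero in total variation. Our main result is the following.

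\begin{thm}\label{main}
Let $\alpha$ be a relatively K\"ahler class.

a) If $\alpha$ is stable, then it contains a weak solution. Moreover, every sequence of approximate solutions has a subsequence converging to a weak solution.

b) Every weak solution is the limit of a sequence of approximate solutions.

c) The class $\alpha$ contains a sequence of approximate solutions if and only if it is semistable.
\end{thm}

\begin{rem}
a) On $\mathbb P(E^*)$, a limit of potentials induced by Hermitian metrics is the logarithm of a semipositive Hermitian form on $E^*$. The condition $\nu\equiv0$ says exactly that this form is nondegenerate.

b) For $m=1$, condition (\ref{sub}) is the positivity of a $(1,1)$-current, and the theorem can be deduced from \cite{Dem,DP}. For $m\ge2$, the potentials are not quasi-plurisubharmonic on $X$. There part a) seems to be new even for line bundles on projective manifolds.
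\end{rem}

Part c) is a special case of a formula valid for all classes.

\begin{thm}\label{thresh}
For every relatively K\"ahler class $\alpha$, we have
\[
\sup_\omega\inf_X\Lambda\omega_H=\min_Y\mu(Y),
\]
where $\omega$ runs over the relatively K\"ahler forms in $\alpha$, and $Y$ over the horizontal subvarieties, $X$ included.
\end{thm}

\begin{rem}
a) For $\alpha=c_1(L)$, the left-hand side is $\lim_k\mu_{\min}(\pi_*L^k)/k$ by \cite[Theorem 1.10]{Fin1}. So semistability implies the asymptotic semistability of the direct images in every dimension. For K\"ahler $\omega_B$, this answers the question in the last remark of \cite{Fin1}.

b) For $m=1$, the formula follows from Demailly-P\u aun \cite{DP}. For projective data, it is in the spirit of the Nakai-Moishezon theorem for heights \cite{Zh1}. Numerical criteria for Hessian equations were recently obtained by Chen-Nie-Xu \cite{CNX} and Fu-Li-Zhang-Zhang \cite{FLZZ}. There the background form is K\"ahler, while here it is the degenerate form $\beta$.
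\end{rem}

Both theorems rest on the fact that the singularities of a degenerate limit are analytic.

\begin{thm}\label{siu}
Let $\theta$ be a smooth closed real $(1,1)$-form on $X$, and assume that $(\theta+dd^c\varphi)\wedge\Omega$ is weakly positive. There are analytic subsets $E_c\subset X$, $c>0$, with horizontal components, such that for almost every $b\in B$,
\[
\{x\in X_b:\nu(x)\ge c\}=E_c\cap X_b\qquad\text{for all }c>0 .
\]
\end{thm}

\begin{rem}
On a single fiber, this is Siu's theorem \cite{Siu}. The point is that the level sets vary holomorphically with $b$, although only one trace of the horizontal Hessian is controlled. For Hermitian forms on $E^*$, the theorem says that their kernels form a coherent subsheaf, as in \cite{UY}. A null set of fibers must be discarded, since one can add to $\varphi$ any quasi-subharmonic function on $B$.
\end{rem}

One might hope that weak solutions are bounded. In fact, no rate can be attached to the vanishing of $\nu$.

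\begin{thm}\label{sharp}
Let $R(t)\ge0$ satisfy $R(t)=o(t)$ as $t\to\infty$. There are a submersion from a K\"ahler threefold to an elliptic curve and a stable class on it, such that every weak solution satisfies
\[
\inf\{\varphi_t(x)+R(t):x\in X_b,\ t\ge0\}=-\infty\qquad\text{for every }b\in B .
\]
In particular, this class contains no solution with bounded potential.
\end{thm}

The class in Theorem \ref{sharp} is irrational. We do not decide whether a stable line bundle always has a bounded or a smooth solution. We also do not treat the Gauduchon bases allowed in \cite{Fin1}.

The proof runs as follows. By a duality in the style of Harvey-Lawson \cite{HL1}, the obstruction to positivity of $\Lambda\omega_H$ is a positive $dd^c$-closed current $T$. Take a smallest subvariety $Y$ charged by $T$. If $Y$ had positive slope, it would carry a strict subsolution, and $T$ would have to charge its fiberwise Lelong sets. By Theorem \ref{siu}, this contradicts the choice of $Y$. The scheme of inducting through Lelong sets comes from \cite{DP,CT}. To prove Theorem \ref{siu}, we turn the Lelong sets into atoms of a closed current on the space of cycles, and show that such atoms move meromorphically.

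Section \ref{s2} contains a regularization theorem, and Section \ref{s3} the study of atoms. Theorem \ref{siu} is proved in Section \ref{s4}. We construct strict subsolutions in Section \ref{s5}, and deduce Theorems \ref{main} and \ref{thresh} in Section \ref{s6}. Section \ref{s7} gives the example.

\section{Horizontally subharmonic functions and their regularization}\label{s2}

In this section, we approximate potentials by smooth functions with a small loss of positivity. Since subvarieties will have to be resolved, we allow singular fibers.

Until the end of Section \ref{s5}, $p:Z\to B$ is a surjective holomorphic map from a compact connected K\"ahler manifold $(Z,\chi)$ of dimension $m+d$, $d\ge0$. We keep the letters $\beta,\Omega$ for the pull-backs to $Z$, and assume $\beta\le\chi$. We denote by $\Delta$ the set of critical values of $p$, and put $Z^\circ:=p^{-1}(B\setminus\Delta)$.

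For a real $(1,1)$-form or current $\gamma$, write $\gamma\succeq0$ if $\gamma\wedge\Omega$ is weakly positive. This defines a convex cone which contains the positive forms and is preserved by holomorphic pull-backs over $B$. At a point of $Z^\circ$, the condition means that $\gamma$ has nonnegative $\beta$-trace on each complex $m$-plane transverse to the fiber. It implies $\gamma\ge0$ on the fiber. If $\gamma$ is positive on the fiber, then
\begin{equation}\label{split}
\gamma\wedge\Omega=(\gamma_V+\Lambda\gamma_H\cdot\beta)\wedge\Omega ,
\end{equation}
so that $\gamma\succeq0$ if and only if $\Lambda\gamma_H\ge0$. By (\ref{split}) and continuity, $\gamma_1\wedge\dots\wedge\gamma_k\wedge\Omega$ is strongly positive whenever the $\gamma_i\succeq0$ are continuous forms.

Let $\theta$ be a smooth closed real $(1,1)$-form. We call $\varphi\in L^1_{loc}(Z^\circ)$ \emph{$\theta$-subharmonic} if $\theta+dd^c\varphi\succeq0$; compare the subharmonicity on graphs in \cite{Wu}. This is a family of linear elliptic inequalities $(\theta+dd^c\varphi)\wedge\Omega\wedge\sigma\ge0$, indexed by the strictly strongly positive $(d,d)$-forms $\sigma$. Hence the essential upper limit of $\varphi$ is an upper semicontinuous representative, which we always use, and it is a viscosity subsolution \cite{HL2}. That is, $\theta+dd^cf\succeq0$ at each point where a $C^2$ function $f$ touches $\varphi$ from above.

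Adding to $f$ large multiples of the squared distance to a fiber, we see that $\varphi$ is $\theta$-plurisubharmonic or $\equiv-\infty$ on each component of each fiber of $Z^\circ$. The second case occurs only over a null set. We define $\varphi_t$ and $\nu$ as in the introduction.

\begin{prop}\label{reg}
Let $\varphi\le0$ be $\theta$-subharmonic, and let $\gamma\ge0$ be a smooth form with $\theta+\gamma\succeq0$. There is $C>0$ such that for every $\eta>0$ there are $u_j\in C^\infty(Z)$, $j\gg1$, with the following properties.

a) $-\eta j-1\le u_j\le1$.

b) $\theta+\gamma+C\eta\chi+dd^cu_j\succeq0$ on $Z$, and $\theta+C\eta\chi+dd^cu_j\succeq0$ on $\{u_j>-\eta j+1\}$.

c) For almost every $b$, and $j$ large depending on $b$, we have on $Z_b$
\[
\max(\varphi_{j+C_b},-\eta j)-C_b\eta\ \le\ u_j\ \le\ \max(\varphi_{j-C_b},-\eta j)+C_b\eta ,
\]
where $C_b$ is independent of $\eta$ and locally bounded on $B\setminus\Delta$.
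\end{prop}

\begin{proof}
We glue local regularizations as in B\l ocki-Ko\l odziej \cite{BK} and Chen \cite{Ch}. To get constants which are uniform near the singular fibers, we use flows of vertical vector fields in place of translations.

\emph{Step 1: regularization along the fibers.}
Take finitely many open sets $U_i''\Subset U_i'\Subset U_i$ such that the $U_i''$ cover $Z$. We require that near $\overline U_i$ we have $\theta=dd^c\vartheta_i$, and that the coherent sheaf $\ker dp\subset TZ$ is generated there by holomorphic vector fields $V_{i,1},\dots,V_{i,l}$. For small $a\in L^\infty([0,1],\mathbb C^l)$, let $g_a$ be the time-one flow of $\sum_ka_k(s)V_{i,k}$. It is a local biholomorphism over $B$, and $g_{\zeta a}(x)$ is holomorphic in $\zeta\in\mathbb C$. Put
\[
B_i(x,r):=\{g_a(x):\|a\|_\infty\le r\}.
\]
These sets are compact, depend upper semicontinuously on $x$, and have diameter $O(r)$. Concatenating paths gives $B_i(x',r)\subset B_i(x,r+s)$ for $x'\in B_i(x,s)$. Over compact subsets of $B\setminus\Delta$, they are comparable with the balls of the fibers. Each system of generators is a combination of any other with bounded coefficients. So there is $A>1$ with $B_i(x,r)\subset B_k(x,Ar)$ for all $x\in U_i'\cap U_k'$ and small $r$.

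On $U_i'\cap Z^\circ$, define
\[
\Phi_i(x,r):=\max_{B_i(x,r)}(\varphi+\vartheta_i)-\vartheta_i(x).
\]
This function is upper semicontinuous in $x$, and differs from $\max_{B_i(x,r)}\varphi$ by $O(r)$. It satisfies $\theta+dd^c\Phi_i\succeq0$ in the viscosity sense, because $g_a$ preserves the cone. It is convex and increasing in $\log r$, because $\zeta\mapsto(\varphi+\vartheta_i)(g_{\zeta a}(x))$ is subharmonic.

Let $r=e^{-j}$ and $\ell=-\eta j$, with $j$ large. At a fixed radius, $\Phi_i$ is bounded above. By convexity, if $\Phi_i(x,r')\ge\ell-1$ for some $r'\in[r,Ar]$, then the slope of $\Phi_i(x,\cdot)$ with respect to the logarithm of the radius is at most $2\eta$ on $[r,r']$. The two inclusions above now give two conclusions. First, $\max(\Phi_i(\cdot,r),\ell)$ is Lipschitz along the fibers, locally uniformly on $Z^\circ$. Second,
\begin{equation}\label{overlap}
\Phi_i(x,r)\ge\ell\quad\Longrightarrow\quad\Phi_k(x,r)\ge\Phi_i(x,r)-3\eta\log A .
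\end{equation}

Choose smooth $\tau_i:Z\to[-1,0]$, equal to $0$ on $U_i''$ and to $-1$ near $\partial U_i'$. Choose a quasi-plurisubharmonic $\psi\le0$ which is smooth on $Z^\circ$ and tends to $-\infty$ along $p^{-1}(\Delta)$. Put
\[
u(x):=\max\Big\{\ell,\ \max_{i:\,x\in U_i'}\big(\Phi_i(x,r)+4\eta\log A\cdot\tau_i(x)+\eta\psi(x)\big)\Big\}.
\]
By (\ref{overlap}), the $i$-th term plays no role near $\partial U_i'$. Thus $u$ is bounded, upper semicontinuous, Lipschitz along the fibers, and equal to $\ell$ near $p^{-1}(\Delta)$. It satisfies the bounds in c). With $\Theta:=\theta+C\eta\chi$ for a suitable $C$, we have in the viscosity sense
\begin{equation}\label{visc}
\Theta+\gamma+dd^cu\succeq0\ \text{ everywhere},\qquad\Theta+dd^cu\succeq0\ \text{ where }u>\ell .
\end{equation}
Indeed, a test function at a point where $u=\ell$ has a local minimum there.

\emph{Step 2: regularization along the base.}
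Fix $j$. Cover the closure of $\{u>\ell\}$ by finitely many charts $(z,w)$ in which $p(z,w)=z$. On slightly smaller charts, put
\[
u^\eps(z,w):=\sup_{z',w'}\Big\{u(z',w')-\frac{{\rm dist}_B(z,z')^2+|w-w'|^2}{\eps}\Big\}.
\]
Complete the cover by one open set, relatively compact in the interior of $\{u=\ell\}$, on which $u^\eps:=\ell$. The maximizers lie within $O(\sqrt\eps)$ of $(z,w)$. The functions $u^\eps$ are semiconvex, and by Dini's theorem they decrease to $u$ uniformly on each fiber. Two of them differ by $O(\sqrt\eps)$ on overlaps. This is because the points $(z',w)$ of two charts lie in the same fiber, at distance $O(\sqrt\eps)$, and $u$ is Lipschitz along the fibers.

Let $f$ touch $u^\eps$ from above at $(z_0,w_0)$, with maximizer $(z_0',w_0')$. Choose a complex affine map $g$ with $g(z_0)=z_0'$, $g^*\omega_B=\omega_B$ at $z_0$, and $|dg-{\rm Id}|\le C|z_0-z_0'|$. The map $G(z,w)=(g(z),w+w_0'-w_0)$ preserves the cone at $(z_0,w_0)$. Up to a constant, the function $f+{\rm dist}_B(z,g(z))^2/\eps$ touches $u\circ G$ from above.

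The function ${\rm dist}_B^2$ vanishes to second order on the diagonal, and both $g(z)-z$ and its differential are $O(|z_0-z_0'|)$ at $z_0$. Hence the Hessian of ${\rm dist}_B(z,g(z))^2$ at $z_0$ is $O(|z_0-z_0'|^2)$. It follows that $u^\eps$ satisfies (\ref{visc}) after adding $O(\sqrt\eps)\chi+e_\eps\beta$ to $\Theta$. Here $e_\eps(b)$ is a constant times the maximum of ${\rm dist}_B(b,z')^2/\eps$, taken over all charts, all points over $b$ and all maximizers.

The functions $e_\eps$ are upper semicontinuous and uniformly bounded. They tend to zero pointwise, since the penalty is at most $u(z',w')-u(z,w)$, and $u$ is upper semicontinuous and continuous on $Z_b$. Choose uniformly bounded smooth majorants $\tilde e_\eps$ whose means $\bar e_\eps$ tend to zero, and solve
\[
dd^ch_\eps\wedge\omega_B^{m-1}=(\tilde e_\eps-\bar e_\eps)\,\omega_B^m,\qquad\int_Bh_\eps\,\omega_B^m=0 .
\]
By the $L^q$-estimates, $h_\eps\to0$ uniformly. The functions $u^\eps+p^*h_\eps$ satisfy (\ref{visc}) up to an error $o(1)\chi$, with the level $\ell$ raised by $o(1)$.

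By semiconvexity, these inequalities hold for currents. They survive mollification in the chart with an arbitrarily small loss. To see this, add a fixed multiple of the Euclidean form to make the currents positive. The traces of a positive form on a given transverse $m$-plane, taken with respect to $\omega_B(z)$ and $\omega_B(z')$, have ratio $1+O(|z-z'|)$.

Finally, glue the mollified functions by a regularized maximum, after adding cut-off functions of size $O(\sqrt\eps)$. For small $\eps$, the result $u_j$ satisfies a) and b). Moreover, $|u_j-u|\le\eta$ over the complement of a subset of $B$ of measure $2^{-j}$. The Borel-Cantelli lemma gives c).
\end{proof}

We record what c) and the convexity properties of plurisubharmonic functions give on almost every fiber. For points $x_j\to x$ of this fiber,
\begin{equation}\label{F1}
\lim u_j(x)/j=-\min(\nu(x),\eta),\qquad\liminf u_j(x_j)/j\ge-\nu(x).
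\end{equation}
If $\nu\ge a$ on a compact subset $K$ of this fiber, then on the fiber
\begin{equation}\label{F2}
u_j\le\max\big(a\log({\rm dist}(\cdot,K)+e^{-j}),-\eta j\big)+O(1).
\end{equation}

\section{Directed currents and meromorphic multisections}\label{s3}

We now study the currents dual to the cone of Section \ref{s2}. The aim is to show that, for a closed current, the atoms on the fibers lie on subvarieties.

A positive current $T$ of bidimension $(1,1)$ on $Z$ is \emph{directed} if $T\wedge p^*\gamma=0$ for every $(1,1)$-form $\gamma$ on $B$ with $\gamma\wedge\omega_B^{m-1}=0$. For instance, $\gamma_1\wedge\dots\wedge\gamma_d\wedge\Omega$ is directed if $\gamma_i\succeq0$. Put $\lambda_T:=T\wedge\beta$.

Norm the $(1,0)$-covectors on $B$ by $|\zeta|^2\omega_B^m=\imun\zeta\wedge\bar\zeta\wedge\omega_B^{m-1}$. The coefficients of $T$ define a semipositive Hermitian form on the $(1,0)$-covectors of $Z$, which is conformal to this norm on $p^*T^*B$. Orthogonal projection onto $p^*T^*B$ gives a decomposition
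\begin{equation}\label{dec}
T=T^h+T^v,\qquad\pair{T^h}{\imun\xi\wedge\bar\xi}=\int|v^*\xi|^2\,d\lambda_T .
\end{equation}
Here $v(x):T_{p(x)}B\to T_xZ$ is a complex linear right inverse of $dp$, it belongs to $L^2(\lambda_T)$, and $T^v$ is positive and annihilated by the $1$-forms from $B$. In particular, $T\wedge\gamma\ge0$ on $Z^\circ$ when $\gamma\succeq0$.

The push-forward of a directed current is a multiple $F\omega_B^{m-1}$. If $T$ is \emph{pluriharmonic}, that is, $dd^cT=0$, then $F$ is harmonic, hence constant. So $\lambda_T=\int_B\lambda_b\,\omega_B^m(b)$ for measures $\lambda_b$ on $Z_b$ of constant mass.

The next lemma is a version of the Skoda-El Mir argument. It does not involve $p$.

\begin{lem}\label{ext}
Let $W\subset Z$ be Zariski open and dense, and let $T$ be a positive pluriharmonic current of bidimension $(1,1)$ on $W$. Suppose that there are a smooth form $\chi_0\ge0$ on $W$ with $\pair T{\chi_0}<\infty$, and $\psi\in C^\infty(W)$, tending to $-\infty$ along $Z\setminus W$, with $\chi_0+dd^c\psi\ge\chi$. Then $T$ has finite mass, and its extension by zero is pluriharmonic. Moreover, there are $\rho_j\in C_c^\infty(W,[0,1])$ with $\rho_j\to1$ on $W$ and $\pair T{\imun\partial\rho_j\wedge\dbar\rho_j}\to0$.
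\end{lem}

\begin{proof}
Let $h$ be smooth and convex, with $h=0$ on $(-\infty,-3]$, $h'=1$ on $[-1,\infty)$, and $h''>0$ on $(-3,-1)$. Testing $dd^cT=0$ on $jh(\psi/j)$ gives
\[
\pair T{h'(\psi/j)(\chi_0+dd^c\psi)}+j^{-1}\pair T{h''(\psi/j)\imun\partial\psi\wedge\dbar\psi}\le\pair T{\chi_0}.
\]
So $T\wedge\chi$ and $T\wedge dd^c\psi$ have finite mass, and the mass of $T\wedge\imun\partial\psi\wedge\dbar\psi$ on $\{-5j/2\le\psi\le-3j/2\}$ is $O(j)$. Take $\rho_j=\rho(\psi/j)$, where $\rho$ goes from $0$ to $1$ within $[-5/2,-3/2]$. Then $T\wedge\imun\partial\rho_j\wedge\dbar\rho_j$ and $T\wedge dd^c\rho_j$ have mass $O(1/j)$. For $f\in C^\infty(Z)$, let $j\to\infty$ in $\pair T{dd^c(\rho_jf)}=0$, using the Cauchy-Schwarz inequality for the mixed term.
\end{proof}

We use the lemma in two situations where $\psi$ is known to exist.
\begin{itemize}
\item[(i)] $T$ is the restriction of a positive pluriharmonic current on $Z$, and $\chi_0=C\chi$. In particular, the part of such a current carried by an analytic subset is pluriharmonic.
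\item[(ii)] $W$ is Zariski open in the smooth locus of a compact K\"ahler space, $\chi_0$ is a large multiple of the K\"ahler form of that space, and $Z$ is a resolution obtained by blowing up outside $W$.
\end{itemize}

We also need the following regularity theorem. On almost every line, it is due to Uhlenbeck-Yau \cite{UY}, see \cite[Theorem 6.24]{LT}. The passage from almost all lines to the whole domain is, for K\"ahler targets, due to Shiffman \cite{Shi}; see also \cite[\S1]{Can}.

\begin{thm}\label{shif}
A $W^{1,2}$ map from a complex manifold to a compact K\"ahler manifold, whose differential is complex linear almost everywhere, agrees almost everywhere with a meromorphic map.
\end{thm}

\begin{prop}\label{atoms}
Let $S$ be a closed directed current on $Z$. There are countably many horizontal subvarieties of dimension $m$ whose union contains the atoms of $\lambda_b$ for almost every $b$.
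\end{prop}

\begin{proof}
\emph{Step 1.}
For $f\in C^\infty(Z,\mathbb R)$, put $F_f(b):=\int f\,d\lambda_b$, so that $p_*(fS)=F_f\,\omega_B^{m-1}$. Since $S$ is closed, (\ref{dec}) gives
\begin{equation}\label{chain}
\partial F_f=\int v^*\partial f\,d\lambda_b,\qquad dd^cF_f\wedge\omega_B^{m-1}=p_*(dd^cf\wedge S).
\end{equation}
In particular, $F_f\in W^{1,2}\cap L^\infty$. For $K\in C^\infty(Z^k)$ and points $x_1,\dots,x_k$ of one fiber, put $DK:=\sum_iv(x_i)^*\partial_{x_i}K$. By the Leibniz rule and the density of sums of tensor products,
\begin{equation}\label{chaink}
\partial\int K\,d\lambda_b^{\otimes k}=\int DK\,d\lambda_b^{\otimes k}.
\end{equation}

\emph{Step 2: there are $\kappa_j\in C^\infty(Z^2,[0,1])$, converging pointwise to the indicator function of the diagonal, with}
\begin{equation}\label{cap}
\int_B\int|D\kappa_j|^2\,d\lambda_b^{\otimes2}\,\omega_B^m\to0 .
\end{equation}
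Define a positive current $H$ on $Z^2$ by
\[
\pair H{\imun\xi\wedge\bar\xi}:=\int_B\int|(v(x_1),v(x_2))^*\xi|^2\,d\lambda_b^{\otimes2}\,\omega_B^m .
\]
By Lemma \ref{ext}, applied to the complement of the diagonal, it suffices to dominate $H$ by a positive pluriharmonic current.

Let $P_t$ be the heat semigroup of $B$, and let $\lambda_b^t$ be the measure on $Z$ defined by $\int g\,d\lambda^t_b=P_tF_g(b)$. The positive currents $S^v(x_1)\otimes\lambda^t_{p(x_1)}(x_2)$, tangent to the first factor, have bounded mass. Let $\Sigma$ be a weak limit as $t\to0$, and let $\Sigma'$ be its image under the exchange of the factors.

The mass of $S^h$ projects to an absolutely continuous measure on $B$, and $P_tF_g\to F_g$ boundedly almost everywhere and in $W^{1,2}$. So for $K=f\otimes g$, (\ref{chain}) gives
\[
\pair{H+\Sigma}{dd^c_{x_1}K}=\lim\int_BP_tF_g\;dd^cF_f\wedge\omega_B^{m-1}=-{\rm Re}\int_B\pair{\partial F_f}{\partial F_g}\,\omega_B^m .
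\]
The same holds for $H+\Sigma'$ and the second variable. The mixed part of $dd^cK$ pairs only with $H$, and contributes $2\,{\rm Re}\int_B\pair{\partial F_f}{\partial F_g}\omega_B^m$. The sum is zero. By density, $H+\Sigma+\Sigma'$ is pluriharmonic.

\emph{Step 3: the masses of the atoms are constant.}
For $k\ge2$, apply (\ref{chaink}) to $f(x_1)\prod_{i=2}^k\kappa_j(x_1,x_i)$, and let $j\to\infty$. By (\ref{cap}),
\begin{equation}\label{mom}
\partial\sum_x\lambda_b\{x\}^kf(x)=\sum_x\lambda_b\{x\}^k\,v(x)^*\partial f ,
\end{equation}
where the sums run over the atoms of $\lambda_b$. Taking $f=1$, we see that the measure $\sum_x\lambda_b\{x\}^2\delta_{\lambda_b\{x\}}$ on a bounded interval has constant moments. So the list of masses, with multiplicities, is the same for almost every $b$.

Fix a mass $s$ in this list, with multiplicity $N$, and let $A_b$ be the set of atoms of mass $s$. The indicator function of $\{s\}$ is a bounded pointwise limit of polynomials. Hence (\ref{mom}) gives
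\begin{equation}\label{multi}
\partial\sum_{x\in A_b}f(x)=\sum_{x\in A_b}v(x)^*\partial f,\qquad\int_B\sum_{x\in A_b}|v(x)|^2\,\omega_B^m<\infty .
\end{equation}

\emph{Step 4: the atoms move meromorphically.}
Let $W$ be the manifold of $N$-point subsets of $Z$. It is Zariski open in ${\rm Sym}^NZ$, which is a K\"ahler space \cite{Var}. Let $\overline W$ be a resolution as in (ii), and put $\sigma(b):=A_b\in W$. The maps $v(x)$, $x\in A_b$, define a complex linear map $w:T_bB\to T_{\sigma(b)}W$, which is square integrable for $\chi_0$.

As in (\ref{chaink}), we deduce from (\ref{multi}) that $d(K\circ\sigma)=w^*dK$ for $K\in C^\infty_c(W)$. A compactly supported $1$-form $\zeta$ on $W$ is a finite sum of forms $K_1\,dK_2$ with $K_i\in C_c^\infty(W)$, so $d(w^*\zeta)=w^*d\zeta$. Therefore $\gamma\mapsto\int_Bw^*\gamma\wedge\omega_B^{m-1}$ is a closed positive current on $W$.

By Lemma \ref{ext}, $w$ is square integrable for a metric on $\overline W$, and $(\rho_jK)\circ\sigma\to K\circ\sigma$ in $W^{1,2}$ for every $K\in C^\infty(\overline W)$. Thus $\sigma\in W^{1,2}(B,\overline W)$, and $d\sigma=w$ is complex linear. By Theorem \ref{shif}, $\sigma$ is meromorphic. Its graph determines an $m$-dimensional analytic subset of $Z$ which contains $A_b$ for almost every $b$. There are only countably many values of $s$.
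\end{proof}

\section{Analyticity of the fiberwise Lelong sets}\label{s4}

Here we prove Theorem \ref{siu} in the following more general form, which will be needed for resolutions of subvarieties.

\begin{thm}\label{siuZ}
Let $\varphi$ be $\theta$-subharmonic and bounded above on $Z^\circ$. There are proper analytic subsets $E_c\subset Z$, $c>0$, with horizontal components, such that for almost every $b$ the set $E_c^b:=\{x\in Z_b:\nu(x)\ge c\}$ equals $E_c\cap Z_b$ for all $c>0$.
\end{thm}

Atoms will be produced by the following estimate.

\begin{lem}\label{mass}
Let $w_j$ be smooth plurisubharmonic functions near a closed ball $\mathbb B\subset\mathbb C^k$ centered at $0$. Let $s_j\to0$ and $a>a'$. Assume that $w_j\le a\log s_j+O(1)$ on $\{|z|\le s_j\}$, and that $w_j\ge a'\log s_j-O(1)$ on $\partial\mathbb B$. Then
\[
\liminf\int_{\mathbb B}(dd^cw_j)^k\ge c_k(a-a')^k,
\]
where $c_k>0$ depends only on $k$.
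\end{lem}

\begin{proof}
Put $\tau=(a-a')/3$ and $v_j=\frac\tau2\log(|z|^2+s_j^2)+(a'+\tau)\log s_j$. For large $j$, we have $v_j<w_j$ on $\partial\mathbb B$ and $v_j>w_j$ on $\{|z|\le s_j\}$. By the comparison principle, the mass of $(dd^cw_j)^k$ is at least $\int_{|z|\le s_j}(dd^cv_j)^k$. This is a constant times $\tau^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{siuZ}]
We may assume $\varphi\le0$. The numbers $\nu(x)$ are Lelong numbers of the closed positive currents $(C\chi+dd^c\varphi)\wedge[Z_b]$ on $Z$, whose mass is independent of $b$. So they are uniformly bounded. Apply Proposition \ref{reg} with $\eta$ larger than this bound and with $\gamma$ a multiple of $\chi$. Then $C\chi+dd^cu_j\succeq0$ for some $C$, and $u_j/j\to-\nu$ on almost every fiber.

The sets $E_c^b$ are analytic by \cite{Siu}. We call their irreducible components \emph{Lelong cycles}. Fix $q\ge0$, and consider the relative cycle space, consisting of the pairs $(Y,b)$ where $Y$ is a nonzero $q$-cycle supported in $Z_b$. It has countably many irreducible components. They are compact, and they and their subvarieties have K\"ahler resolutions \cite{Fuj,Var}. The cycles which are not reduced and irreducible form an analytic subset.

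\emph{Step 1.} \emph{Let $V$ be an irreducible compact subvariety of the relative cycle space. Then the Lelong cycles in $V$ which lie over the complement of a null set are contained in countably many horizontal $m$-dimensional subvarieties of $V$.}

We use induction on $\dim V$. We may assume that $V$ dominates $B$, that $k:=\dim V-m\ge1$, and that the general cycle in $V$ is reduced and irreducible. Let $M\to V$ be a K\"ahler resolution. Let $\mathcal Y$ be a resolution of the universal family over $M$, with its maps ${\rm pr}:\mathcal Y\to M$ and ${\rm ev}:\mathcal Y\to Z$.

Choose a Zariski open set $M'\subset M$ which embeds in $V$, and over which ${\rm pr}$ and $M\to B$ are submersions. We also require that for $y\in M'$, the cycle $Y_y$ is reduced and irreducible, and is the bimeromorphic image of ${\rm pr}^{-1}(y)$. By induction, we need only consider Lelong cycles in $M'$.

On $M'$, define the smooth functions
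\[
U_j(y):=\int_{Y_y}u_j\,\chi^q .
\]
The closed positive $(1,1)$-current ${\rm pr}_*{\rm ev}^*\chi^{q+1}$ is smooth on $M'$. Write it as a smooth form plus $dd^c\rho$, with $\rho\le0$. Then
\[
C\,{\rm pr}_*{\rm ev}^*\chi^{q+1}+dd^cU_j={\rm pr}_*{\rm ev}^*\big((C\chi+dd^cu_j)\wedge\chi^q\big)\succeq0 .
\]
Let $\psi$ be quasi-plurisubharmonic on $M$, smooth on $M'$, and tending to $-\infty$ along $M\setminus M'$. Let $w_j$ be a regularized maximum of $U_j+C\rho+\psi$ and $-j^2$. It is smooth on $M$, and on a given compact subset of $M'$ it equals $U_j+C\rho+\psi$ for large $j$. For a fixed K\"ahler form $\chi_M$, we have $\omega_j:=\chi_M+dd^cw_j\succeq0$.

The closed directed currents $\omega_j^k\wedge\Omega$ have constant mass. After passing to a subsequence, they converge to a closed directed current $S$. Apply Fatou's lemma to a countable dense family of nonnegative test functions. For almost every $b$, the fiber measure of $S$ satisfies
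\begin{equation}\label{fatou}
\lambda_b(K)\ge\liminf\int_K\omega_j^k\qquad\text{for all compact }K\subset M_b .
\end{equation}

Let $y_0\in M'_b$ be a component of $E_a^b$. The analytic sets $E^b_{a'}$ decrease to $E^b_a$ as $a'\uparrow a$, so $E^b_{a'}=E^b_a$ for some $a'<a$. If $y\ne y_0$ is close to $y_0$ in $M_b$, then $Y_y$ passes near a general point of $Y_{y_0}$, where $E_a^b$ coincides with $Y_{y_0}$. Being irreducible and different from $Y_{y_0}$, it is not contained in $E_a^b$. So $\nu<a'$ almost everywhere on $Y_y$.

Let ${\rm vol}$ denote the common $\chi^q$-volume of the cycles. By (\ref{F1}), Fatou's lemma and compactness, $U_j\ge-a'j\,{\rm vol}$ on any fixed small sphere around $y_0$ in $M_b$, for large $j$. By (\ref{F2}), $U_j\le-aj\,{\rm vol}+O(1)$ on $\{|y-y_0|\le e^{-j}\}$. Lemma \ref{mass} and (\ref{fatou}) bound the $\lambda_b$-mass of all small balls around $y_0$ from below by one positive constant. Thus $y_0$ is an atom of $\lambda_b$, and Proposition \ref{atoms} completes Step 1.

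\emph{Step 2.}
An $m$-dimensional family of $q$-cycles sweeps out an analytic subset of $Z$ of dimension at most $m+q$. Hence there are countably many horizontal subvarieties $Y_i\subset Z$ such that, for almost every $b$, each Lelong cycle in $Z_b$ is a component of some $Y_i\cap Z_b$.

Let $(\tilde Y,\tilde\chi)$ be a K\"ahler resolution of $Y_i$, of dimension $m+q$. The functions $v_j=u_j/j$ are uniformly bounded on $\tilde Y$, and $dd^cv_j+(C/j)\tilde\chi\succeq0$. Integration by parts gives
\[
\int_{\tilde Y}\imun\partial v_j\wedge\dbar v_j\wedge\Omega\wedge\tilde\chi^q=O(1/j).
\]
The form $\Omega\wedge\tilde\chi^q$ is strictly positive on a connected Zariski open set. So $\nu=-\lim v_j$ equals a constant $\nu_i$ almost everywhere on $Y_i$. For almost every $b$, this constant is the generic value of $\nu$ on every component of $Y_i\cap Z_b$. Therefore
\[
E_c^b=\bigcup_{\nu_i\ge c}Y_i\cap Z_b .
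\]

It remains to see that $E_c:=\bigcup_{\nu_i\ge c}Y_i$ is a finite union. Choose one such $b$, general enough that no component of $Y_i\cap Z_b$ lies in $Y_l$ unless $Y_i\subset Y_l$. The set $E_c^b$ has finitely many components, so it is contained in finitely many $Y_l$ with $\nu_l\ge c$. These contain all the others.
\end{proof}

\section{Strict subsolutions from positive volume}\label{s5}

This section provides the singular potentials to which Theorem \ref{siuZ} is applied. We carry out the argument of Chiose \cite{Chi} and Popovici \cite{Pop} for Hessian equations, and then pass to an adiabatic limit.

Let $\chi'$ be a K\"ahler form on $Z$. A real $(1,1)$-form $\omega$ is \emph{$k$-positive} for $\chi'$ if $\omega^i\wedge\chi'^{\,m+d-i}>0$ for $1\le i\le k$. We use two known facts, with $k=d+1$.
\begin{itemize}
\item If a class contains a $k$-positive form, then for each smooth volume form $dV$ it contains a $k$-positive form $\omega$ with $\omega^k\wedge\chi'^{\,m-1}=c\,dV$ for a constant $c$ (Sz\'ekelyhidi \cite{Sz}, extending Dinew-Ko\l odziej \cite{DK}).
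\item The $k$-positive forms at a point make up an open convex cone containing the positive forms. It is the hyperbolicity cone of $\omega\mapsto\omega^k\wedge\chi'^{\,m-1}$. For $\omega$ in its closure, $\omega\wedge\chi'^{\,m-1}$ is weakly positive (G\aa rding \cite{Gar}).
\end{itemize}

\begin{prop}\label{morse}
Let $\alpha$ be a real $(1,1)$-class on $Z$ with $\int_Z\alpha^{d+1}\cdot\Omega>0$. Assume that for every $\eps>0$, the class $\alpha+\eps\beta$ contains a smooth form $\omega_\eps\succeq0$ with $\omega_\eps+C_\eps\beta\ge0$ for some $C_\eps$. Then for every smooth $\theta\in\alpha$, there are $\delta>0$ and a $(\theta-\delta\chi)$-subharmonic function $\varphi\le0$.
\end{prop}

\begin{proof}
Put $\chi_t:=\beta+t\chi$ for $0<t\le1$, and $k:=d+1$.

\emph{Step 1: for fixed $\eps$ and small $t$, the form $\omega:=\omega_\eps+\eps\chi$ is $k$-positive for $\chi_t$.}
Let $s(x)$ be the $k$-th smallest eigenvalue of $\beta$ with respect to $\chi$. It vanishes exactly at the critical points of $p$. We have $\omega\ge\eps\chi-C_\eps\chi_t$. Where $s\le s_0$, the eigenvalues of $\omega$ with respect to $\chi_t$ are therefore at least $-C_\eps$, and $k$ of them are at least $\eps/(s_0+t)-C_\eps$. This gives $k$-positivity if $s_0$ and $t$ are small.

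On the compact set $\{s\ge s_0\}$, expand $\omega^i\wedge\chi_t^{m+d-i}$ in $t$. For $i\le d$, the leading term is a positive multiple of $t^{d-i}\omega^i\wedge\chi^{d-i}\wedge\beta^m$. For $i=k$, it is $\omega^{k}\wedge\Omega$. All these terms are positive.

\emph{Step 2: a subsolution for $\chi_t$.}
Let $A:=\alpha+\eps(\beta+\chi)$. Let $\sigma$ be a strictly strongly positive $(d,d)$-form such that $G:=\sigma\wedge\chi_t^{m-1}$ is $dd^c$-closed. Choose a $k$-positive $\omega\in A$ with $\omega^k\wedge\chi_t^{m-1}=c\,\chi\wedge G$, and put
\[
f:=k\,\frac{\omega^{d}\wedge\chi\wedge\chi_t^{m-1}}{\omega^k\wedge\chi_t^{m-1}} .
\]
By hyperbolicity, $f$ is the sum of the reciprocals of the $k$ positive roots of $x\mapsto(\omega-x\chi)^k\wedge\chi_t^{m-1}$. So $\omega-\chi/f$ lies in the closed cone, and $\omega\wedge G\ge\chi\wedge G/f$. By the Cauchy-Schwarz inequality,
\[
\Big(\int\chi\wedge G\Big)^2\le\int\omega\wedge G\cdot\int f\,\chi\wedge G=\int A\cdot G\ \cdot\ \frac kc\int A^d\cdot\chi\cdot\chi_t^{m-1}.
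\]
Since $c\int\chi\wedge G=\int A^k\cdot\chi_t^{m-1}$, we get
\[
\int A\cdot G\ \ge\ \frac{\int A^k\cdot\chi_t^{m-1}}{k\int A^d\cdot\chi\cdot\chi_t^{m-1}}\int\chi\wedge G\ \ge\ 2\delta\int\chi\wedge G .
\]
Here $\delta>0$ is independent of $G$ and of the small parameters $\eps,t$.

We now use Lamari's argument \cite{Lam}. Put $\theta':=\theta+\eps(\beta+\chi)-2\delta\chi$. The functional $\sigma\mapsto\int\theta'\wedge\chi_t^{m-1}\wedge\sigma$ is nonnegative on the strongly positive forms in the kernel of $\sigma\mapsto dd^c(\sigma\wedge\chi_t^{m-1})$. This kernel contains the interior point $\chi^d$ of the cone, so the functional extends from the kernel to a positive one. The operator maps onto the top degree forms of integral zero. Hence the difference of the two functionals is given by a distribution $\varphi$, and $(\theta'+dd^c\varphi)\wedge\chi_t^{m-1}$ is weakly positive. We obtain such $\varphi_j$ for sequences $\eps_j,t_j\to0$.

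\emph{Step 3: passage to the limit.}
Put $L_ju:=dd^cu\wedge\chi^d\wedge\chi_{t_j}^{m-1}$ and $dV:=\chi^{m+d}$. The operators $L_j$ are elliptic on $Z$. On $Z^\circ$, they converge smoothly to the elliptic operator $Lu:=dd^cu\wedge\chi^d\wedge\Omega$. We have $L_j\varphi_j\ge-C\,dV$, so $\varphi_j$ is a function which is bounded above.

Fix a closed ball $K\subset B\setminus\Delta$, and normalize $\varphi_j$ to have supremum $0$ on $p^{-1}(K)$. For $v_j:=\max(\varphi_j,0)$, the measure $L_jv_j+C\,dV$ is positive and has bounded mass. Add its Green potential to $v_j$ on a smooth domain $D$ with $p^{-1}(K)\subset D\Subset Z^\circ$. The sum is nonnegative, solves $L_ju=-C\,dV$, and is bounded in $L^1(p^{-1}(K))$. By Harnack's inequality, the $v_j$ are locally uniformly bounded on $Z^\circ$.

So a subsequence of $\varphi_j$ converges, in $L^1_{loc}(Z^\circ)$ and almost everywhere, to a $(\theta-2\delta\chi)$-subharmonic function $\varphi$. It remains to control $v:=\max(\varphi,0)$ near the singular fibers.

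\emph{Step 4: the upper bound.}
Let $h_M(s):=M(1-e^{-s/M})$. We have $L_jh_M(v_j)\ge-C\,dV-\rho_{j,M}$, where $\rho_{j,M}$ is the positive measure given by the term with $h_M''$ in the chain rule. Since $L_j$ of any function has integral zero, the mass of $\rho_{j,M}$ is
\[
\int(h_M'(v_j)-1)L_jv_j\le C\int(1-e^{-v_j/M})\,dV .
\]
These formulas are justified by first smoothing $v_j$ with the heat flow of $L_j$. As $h_M(v_j)$ is bounded, we can let $j\to\infty$ on all of $Z$. We obtain $Lh_M(v)\ge-C\,dV-\rho_M$, where the mass of $\rho_M$ tends to zero as $M\to\infty$.

The functions $g_M(b):=\int_{Z_b}h_M(v)\chi^d$ vanish on $K$, and their Laplacians have bounded total variation. So they are bounded in $L^1(B)$. Their increasing limit $g(b)=\int_{Z_b}v\,\chi^d$ satisfies
\[
dd^cg\wedge\omega_B^{m-1}\ge-C\,p_*dV=:-F\,\omega_B^m,\qquad F\in L^1(B).
\]
The mean value inequality on complex submanifolds of a Euclidean ball holds with a universal constant. Applying it in finitely many charts of $Z$, we get $\sup_{Z_b}\varphi\le C_1(1+g(b))$ for almost every $b$.

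Write $C_1F=F_1+F_2$, where $F_1$ is bounded and $F_2\ge0$ has mean $\bar F_2\le\delta$. Solve $dd^ch\wedge\omega_B^{m-1}=(F_2-\bar F_2)\omega_B^m$. The Laplacian of $C_1g+h$ is bounded below, so this function is bounded above. Thus $\varphi+p^*h$ is bounded above and $(\theta-\delta\chi)$-subharmonic. We conclude by subtracting a constant.
\end{proof}

\section{Slopes of subvarieties and weak solutions}\label{s6}

We can now prove Theorems \ref{main} and \ref{thresh}. Let $s(\alpha):=\sup_\omega\inf_X\Lambda\omega_H$. Adding $c\beta$ to $\alpha$ adds $c$ to $s(\alpha)$ and to all slopes. If $\omega-c\beta\succeq0$, then $(\omega-c\beta)^{d+1}\wedge\Omega$ is positive. Integrating over $Y$ gives the inequality known from \cite{FLW,Fin1}:
\begin{equation}\label{easy}
s(\alpha)\le\mu(Y)\qquad\text{for every horizontal }Y .
\end{equation}

\begin{lem}\label{dual}
The number $s(\alpha)$ is the minimum of $\pair T\alpha/\pair T\beta$ over the directed pluriharmonic currents $T$ on $X$ with $\lambda_T\ne0$.
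\end{lem}

\begin{proof}
All these quotients are at least $s(\alpha)$, by (\ref{dec}). The class $\alpha-s(\alpha)\beta$ does not meet the open convex cone of smooth forms $\gamma$ satisfying $\gamma-\eps\chi\succeq0$ for some $\eps>0$. The Hahn-Banach theorem gives a pluriharmonic current $T\ne0$ which is nonnegative on this cone, with $\pair T{\alpha-s(\alpha)\beta}\le0$. The closure of the cone contains the positive forms and all real $\gamma$ with $\gamma\wedge\Omega=0$. So $T$ is positive and directed. Finally, $\lambda_T\ne0$, because $\alpha+C\beta$ is K\"ahler for large $C$.
\end{proof}

\begin{lem}\label{pairing}
In the setting of Section \ref{s2}, let $\varphi\le0$ be $\theta$-subharmonic, and assume $\theta+c\beta\succeq0$ for some $c\ge0$. Let $T$ be a directed pluriharmonic current with no mass outside $Z^\circ$. If $\nu=0$ almost everywhere for $\lambda_T$, then $\pair T\theta\ge0$.
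\end{lem}

\begin{proof}
By Proposition \ref{reg} with $\gamma=c\beta$,
\[
0\le\pair T\theta+C\eta\pair T\chi+c\,\lambda_T\{u_j\le-\eta j+1\}.
\]
The measure $\lambda_T$ does not charge the preimage of a null set of $B$. So by (\ref{F1}), the last term tends to zero as $j\to\infty$. Now let $\eta\to0$.
\end{proof}

The key statement locates the currents on which $\alpha$ vanishes.

\begin{prop}\label{null}
Assume $s(\alpha)\ge0$. Let $T$ be a directed pluriharmonic current on $X$ with $\pair T\alpha=0$ and $\lambda_T\ne0$. Let $Y$ have minimal dimension among the irreducible subvarieties with $\lambda_T(Y)>0$. Then $Y$ is horizontal, and $\mu(Y)=0$.
\end{prop}

\begin{proof}
The measure $\pi_*\lambda_T$ is a multiple of $\omega_B^m$, so $Y$ is horizontal. Let $Z\to Y$ be a resolution by blow-ups. Let $W\subset Y_{reg}$ be a Zariski open set over which it is an isomorphism, chosen so that $W\subset Z^\circ$.

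By Lemma \ref{ext} in situation (i), both $T':=1_WT$ and $T-T'$ are pluriharmonic. They are directed, so they pair nonnegatively with $\alpha$. Hence $\pair{T'}\alpha=0$. If $f$ is a local holomorphic function vanishing on $Y$, then testing $dd^cT'=0$ on smooth multiples of $|f|^2$ gives $T'\wedge df\wedge d\bar f=0$. So $T'$ is a pluriharmonic current on the manifold $W$. By Lemma \ref{ext} in situation (ii), it extends by zero to a directed pluriharmonic current on $Z$. By the minimality of $Y$, the measure $\lambda_{T'}$ is nonzero and charges no proper analytic subset of $Z$.

We have $\mu(Y)\ge0$ by (\ref{easy}). Suppose that $\mu(Y)>0$. Since $s(\alpha)\ge0$, each class $\alpha+\eps\beta$ contains a relatively K\"ahler form $\omega_\eps\succeq0$. The pull-backs of these forms to $Z$ satisfy the hypothesis of Proposition \ref{morse}. We get $\delta>0$ and a $(\theta-\delta\beta)$-subharmonic function $\varphi\le0$, with $\theta\in\alpha$. By Theorem \ref{siuZ}, its fiberwise Lelong numbers vanish $\lambda_{T'}$-almost everywhere.

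After a smooth change of potential, $\varphi$ is $(\omega_\eps-\delta\beta)$-subharmonic. Lemma \ref{pairing}, with $c=\delta$, gives
\[
0\le\pair{T'}{\omega_\eps-\delta\beta}=(\eps-\delta)\pair{T'}\beta .
\]
For $\eps<\delta$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thresh}]
We may assume $s(\alpha)=0$. Apply Proposition \ref{null} to a minimizing current from Lemma \ref{dual}. It gives a horizontal $Y$ with $\mu(Y)=0$, and we conclude by (\ref{easy}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\mu(X)=0$. Part c) follows at once from Theorem \ref{thresh}.

\emph{Proof of a).}
By c), there are sequences of approximate solutions $\theta+dd^c\varphi_j$. Normalize them by $\sup\varphi_j=0$. The $\varphi_j$ satisfy the fixed elliptic inequality $dd^c\varphi_j\wedge\chi^n\wedge\Omega\ge-C\chi^{n+m}$. So a subsequence converges in $L^1$ to a $\theta$-subharmonic function $\varphi$. We must show that the sets $E_c$ of Theorem \ref{siu} are empty.

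Suppose they are not. Among the components of all the sets $E_c$, choose one of maximal dimension $m+q$, and call it $Y$. Then $Y\subset E_a$ for some $a>0$, and $k:=n-q\ge1$. We will construct a closed directed current $S$ with
\begin{equation}\label{goal}
\pair S\alpha=0,\qquad\lambda_S(Y)>0 .
\end{equation}
Proposition \ref{null} then gives a horizontal subvariety of slope zero and of dimension at most $\dim Y<\dim X$. This contradicts stability.

Fix $\eps>0$ and a relatively K\"ahler form $\omega_\eps\succeq0$ in $\alpha+\eps\beta$. After a smooth change of potential, $\varphi$ is $\omega_\eps$-subharmonic. Apply Proposition \ref{reg} with $\gamma=0$, and with $\eta<a$ so small that $C\eta\le\eps$. Then $\omega_j':=\omega_\eps+\eps\chi+dd^cu_j\succeq0$, and the currents
\[
S_j:=\omega_j'^{\,k}\wedge\omega_\eps^q\wedge\Omega
\]
are closed and directed.

Fix $b$ outside a null set. By the maximality of $q$, the set $E_{\eta/2}\cap X_b$ coincides with $Y_b:=Y\cap X_b$ near a general point of $Y_b$. Choose coordinates $(w',w'')\in\mathbb C^k\times\mathbb C^q$ there, with $Y_b=\{w'=0\}$. Put $s_j:=e^{-\eta j/a}$. On each slice $\{w''={\rm const}\}$, (\ref{F2}) gives $u_j\le a\log s_j+O(1)$ for $|w'|\le s_j$. On any fixed small sphere of the slice, (\ref{F1}) gives $u_j\ge\frac a2\log s_j$ for large $j$. By Lemma \ref{mass}, the mass of $\omega_j'^{\,k}$ on every small ball of the slice is asymptotically at least $c:=c_k(a/2)^k$. This constant does not depend on $\eps$, $\eta$ or $b$.

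Let $Q$ be a weak limit of $\omega_j'^{\,k}|_{X_b}$. By the Skoda-El Mir theorem and the support theorem, $1_{Y_b}Q$ is a linear combination of the components of $Y_b$. Testing it against $(dd^c|w''|^2)^q$ shows that the coefficients are at least $c$. So for every open set $O\supset Y$,
\[
\liminf_j\int_{O\cap X_b}\omega_j'^{\,k}\wedge\omega_\eps^q\ \ge\ c\int_{Y_b}\alpha^q=:c_0>0,
\]
where $c_0$ is the same for almost every $b$. Integrating over $B$, we see that a weak limit $S_\eps$ of the $S_j$ satisfies $\lambda_{S_\eps}(Y)\ge c_0$.

The class of $S_\eps$ is $(\alpha+\eps\beta+\eps\chi)^k(\alpha+\eps\beta)^q\,\Omega$, so these currents have bounded mass. Let $S$ be a weak limit as $\eps\to0$. Since $Y$ is closed, $\lambda_S(Y)\ge c_0$. Also $\pair S\alpha=\int_X\alpha^{n+1}\cdot\Omega=0$. This proves (\ref{goal}).

\emph{Proof of b).}
Let $\theta+dd^c\varphi$ be a weak solution, with $\theta$ relatively K\"ahler. Lemma \ref{pairing} gives $\pair T\alpha\ge0$ for every directed pluriharmonic $T$. So $s(\alpha)\ge0$ by Lemma \ref{dual}, and the forms $\omega_\eps$ exist as above.

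Choose the K\"ahler form $\chi$ in a class $\alpha+C'\beta$, and apply Proposition \ref{reg} as in a). The forms
\[
\frac{\omega_\eps+2\eps\chi+dd^cu_j-\eps(1+2C')\beta}{1+2\eps}
\]
are relatively K\"ahler, lie in $\alpha$, and have horizontal mean curvature at least $-O(\eps)$. Here $\Delta$ is empty. So by Proposition \ref{reg}c), every $L^1$-limit of the $u_j$ differs by $O(\eta)$ from the function being regularized. A diagonal sequence, with $j\to\infty$, then $\eta\to0$, then $\eps\to0$, converges to $\theta+dd^c\varphi$.
\end{proof}

\section{A stable fibration without bounded solutions}\label{s7}

We end with the proof of Theorem \ref{sharp}. It is a Baire category argument of the kind used in small divisor problems. It exploits the failure of openness of nefness for real classes, a phenomenon found on rational surfaces by Lesieutre \cite{Les}.

\emph{The family.}
Start from an elliptic K3 surface with fiber class $f$. Write its lattice as $(\mathbb Ze\oplus\mathbb Zf)\oplus\Lambda'$, where $e^2=0$, $e\cdot f=1$, and $\Lambda'$ is even unimodular of rank $20$. The small deformations $S'$ on which $f$ stays of type $(1,1)$ remain elliptic. They are parametrized by the periods $\sigma'+sf$, with $\sigma'\in\Lambda'_{\mathbb C}$ and $s\in\mathbb C$.

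For $x\in\Lambda'_{\mathbb R}$, the class $a:=e+x-\frac12x^2f$ satisfies $a^2=0$ and $a\cdot f=1$. It has type $(1,1)$ if and only if $s=-x\cdot\sigma'$. So the pairs $(S',a)$ form a manifold $P$, with local coordinates $([\sigma'],x)$, which submerses onto the deformation space.

Fix a double cover $B\to\mathbb P^1$ by an elliptic curve, branched over four regular values of the fibrations. Let $S:=S'\times_{\mathbb P^1}B$, with projections $g:S\to S'$ and $h:S\to B$. Put $X:=S\times B$, and let $\pi$ be the second projection. Let $dz$ be a nonzero holomorphic $1$-form on $B$, and fix $\kappa\in\mathbb C$ outside ${\rm End}(B)\otimes\mathbb Q$. Define
\[
\zeta:=\pi^*dz-\kappa\,h^*dz,\qquad\tau:=\imun\zeta\wedge\bar\zeta,\qquad\alpha:=g^*a+[\tau].
\]
The form $\tau$ is the pull-back of a semipositive form on $B\times B$ which, by the choice of $\kappa$, has positive degree on every curve. Since $a^2=0$ and $\tau^2=0$, we have $\alpha^3=0$.

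\emph{The class $\alpha$ is stable for a residual set of parameters.}
For a residual set in $P$, the N\'eron-Severi group of $S'$ is $\mathbb Zf$. Then $S'$ is not projective, its only curves are fibers, and its K\"ahler cone is the positive cone. So $a$ is nef, and $a+cf$ is K\"ahler for $c>0$. The restriction of $\alpha$ to a fiber of $\pi$ is $g^*(a+cf)$ with $c>0$. Thus $\alpha$ is relatively K\"ahler, and $\mu(X)=0$.

A horizontal curve maps onto a curve in $B\times B$, so it has positive degree. A horizontal surface $Y$ cannot dominate $B\times B$. Indeed, it would then be Moishezon, its image in $S'$ would lie in a fiber, and $h$ would be constant on it. So $Y$ is a family of fibers of $h$ over a curve $D\subset B\times B$, and
\[
\int_Y\alpha^2=2(a\cdot f)\int_D\tau>0 .
\]

\emph{For a dense set of parameters, there is a curve $C\subset S'$ with $a\cdot C<0$.}
Let $k$ be an odd prime, and let $y\in\Lambda'$ satisfy $y^2\equiv-2\pmod k$. Since $\Lambda'$ is even, there is an integer $l$ such that $\delta:=ke+y+lf$ has square $-2$. For $x=y/k$, we find
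\[
\delta\cdot(\sigma'+sf)=0,\qquad\delta\cdot f=k,\qquad\delta\cdot a=-1/k .
\]
By Riemann-Roch, $\delta$ is effective, and one of its components is the required curve.

The points $y/k$ equidistribute in $\Lambda'_{\mathbb R}/\Lambda'$ as $k\to\infty$. Indeed, by the formula for Gauss sums, the congruence has $k^{19}+O(k^{10})$ solutions modulo $k$, and the sum of a fixed nontrivial character over them is $O(k^{10})$. So these parameters are dense in $P$.

For such a parameter, let $\tilde C\subset S$ be a curve over $C$. On the surface $\tilde C\times B$, we have $\int\alpha\cdot\tau<0$, while $\tau\ge0$. So $\alpha$ is not pseudoeffective on the normalization of this surface. By Demailly's regularization theorem \cite{Dem}, every positive current in $\alpha$ then has positive Lelong number at every point of $\tilde C\times B$. This surface meets all the fibers of $\pi$.

\emph{Conclusion.}
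Shrinking $P$, identify all the manifolds $X$ with one Riemannian manifold, compatibly with $\pi$. Choose smooth forms $\theta\in\alpha$ depending continuously on the parameter. Let $P_N\subset P$ be the set of parameters for which there are a $\theta$-plurisubharmonic function $\varphi$ with $\sup\varphi=0$ and a point $b\in B$ such that
\[
\varphi_t(x)\ge-R(t)-N\qquad\text{for all }x\in X_b,\ t\ge0 .
\]
By the compactness of normalized quasi-plurisubharmonic functions and Hartogs' lemma, $P_N$ is closed. Since $R(t)=o(t)$, such a function $\varphi$ has zero Lelong numbers along $X_b$. So $P_N$ misses the dense set found above, and it is nowhere dense.

By Baire's theorem, some parameter outside $\bigcup_NP_N$ gives a stable class. As $m=1$ and $\mu(X)=0$, its weak solutions are positive currents in $\alpha$. This proves Theorem \ref{sharp}. \qed

\begin{thebibliography}{99}
\small
\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, On regularization of plurisubharmonic functions on manifolds, Proc. Amer. Math. Soc. 135 (2007).
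\bibitem{Can} R. Caniato, Sharp partial regularity of weakly pseudoholomorphic maps into projective algebraic varieties, arXiv:2611.24815.
\bibitem{Ch} G. Chen, The J-equation and the supercritical deformed Hermitian-Yang-Mills equation, Invent. Math. 225 (2021).
\bibitem{CNX} G. Chen, S. Nie, Y. Xu, A numerical criterion for complex Hessian type equations on projective manifolds, arXiv:2608.03815.
\bibitem{Chi} I. Chiose, The K\"ahler rank of compact complex manifolds, J. Geom. Anal. 26 (2016).
\bibitem{CT} T. Collins, V. Tosatti, K\"ahler currents and null loci, Invent. Math. 202 (2015).
\bibitem{Dem} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem{DP} J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004).
\bibitem{DK} S. Dinew, S. Ko\l odziej, Liouville and Calabi-Yau type theorems for complex Hessian equations, Amer. J. Math. 139 (2017).
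\bibitem{Don} S. K. Donaldson, Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles, Proc. London Math. Soc. 50 (1985).
\bibitem{FLW} H. Feng, K. Liu, X. Wan, Geodesic-Einstein metrics and nonlinear stabilities, Trans. Amer. Math. Soc. 371 (2019).
\bibitem{Fin1} S. Finski, Lower bounds on fibered Yang-Mills functionals: generic nefness and semistability of direct images, Anal. PDE 19 (2026), arXiv:2402.08598.
\bibitem{Fin2} S. Finski, About Wess-Zumino-Witten equation and Harder-Narasimhan potentials, arXiv:2407.06034.
\bibitem{FLZZ} J. Fu, X. Li, D. Zhang, Z. Zhang, Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds, arXiv:2609.40238.
\bibitem{Fuj} A. Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces, Publ. RIMS 14 (1978).
\bibitem{Gar} L. G\aa rding, An inequality for hyperbolic polynomials, J. Math. Mech. 8 (1959).
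\bibitem{HL1} R. Harvey, H. B. Lawson, An intrinsic characterization of K\"ahler manifolds, Invent. Math. 74 (1983).
\bibitem{HL2} R. Harvey, H. B. Lawson, The equivalence of viscosity and distributional subsolutions for convex subequations -- a strong Bellman principle, Bull. Braz. Math. Soc. 44 (2013).
\bibitem{Kob} S. Kobayashi, Complex Finsler vector bundles, Contemp. Math. 196 (1996).
\bibitem{Lam} A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, Ann. Inst. Fourier 49 (1999).
\bibitem{Les} J. Lesieutre, The diminished base locus is not always closed, Compos. Math. 150 (2014).
\bibitem{LT} M. L\"ubke, A. Teleman, The universal Kobayashi-Hitchin correspondence on Hermitian manifolds, Mem. Amer. Math. Soc. 183 (2006), arXiv:math/0402341.
\bibitem{Pop} D. Popovici, Sufficient bigness criterion for differences of two nef classes, Math. Ann. 364 (2016).
\bibitem{Shi} B. Shiffman, Separately meromorphic mappings into compact K\"ahler manifolds, in Contributions to complex analysis and analytic geometry, Vieweg, 1994.
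\bibitem{Siu} Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, Invent. Math. 27 (1974).
\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, J. Differential Geom. 109 (2018).
\bibitem{UY} K. Uhlenbeck, S.-T. Yau, On the existence of Hermitian-Yang-Mills connections in stable vector bundles, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Var} J. Varouchas, K\"ahler spaces and proper open morphisms, Math. Ann. 283 (1989).
\bibitem{Wu} K.-R. Wu, A potential theory for the Wess-Zumino-Witten equation in the space of K\"ahler potentials, arXiv:2410.00710.
\bibitem{Zh1} S.-W. Zhang, Positive line bundles on arithmetic varieties, J. Amer. Math. Soc. 8 (1995).
\bibitem{Zh2} S.-W. Zhang, Heights and energies of polarized fibrations of varieties I, II, arXiv:2611.23739, arXiv:2611.31691.
\end{thebibliography}

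\end{document}
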